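\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oi}[1]{O(#1^{-\infty})}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

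\begin{document}

\title{A linear light cone for continuum quantum gases\\ at zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Lieb--Robinson bound with a linear light cone for non-relativistic bosons and fermions in the continuum, in any dimension and at any chemical potential. The pair potential is smooth, superstable and of finite range. There is no ultraviolet cutoff and no smallness condition. The bound holds uniformly in the volume, on all states of bounded energy above the ground state. We show that on these states the Hamiltonian is exactly equal to that of a lattice system with bounded, rapidly decaying interactions. The construction starts from the time-dependent exponential weights that Hairer and Labb\'e used for stochastic heat equations on the whole space.
\end{abstract}

\tableofcontents

\section{Introduction}

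This article is about the many-body Schr\"odinger operator
\begin{equation}\label{e:H}
\sum_{i}\big(-\Delta_{x_i}+U(x_i)\big)+\sum_{i<j}V(x_i-x_j)\;,\tag{H}
\end{equation}
acting on the bosonic or fermionic Fock space $\cF$ over the torus $\T_L=(\R/L\Z)^d$, $d\ge1$. The chemical potential is included in $U$, so that the ground state typically contains of the order of $L^d$ particles. We ask whether a local disturbance of this gas spreads at a finite speed, uniformly in $L$.

For lattice systems with bounded interactions, this is the content of the theorem of Lieb and Robinson~\cite{LR}. Linear light cones are also known for interactions decaying like a large power of the distance~\cite{CL,KS}. For lattice bosons the interactions are unbounded and the estimates depend on the state, see for instance~\cite{YL,KVS,DLL}.

Much less is known in the continuum. A single particle of bounded energy has a maximal velocity~\cite{SS,APSS}, but this says little about a gas whose total kinetic energy is proportional to the volume. Gebert, Nachtergaele, Reschke and Sims~\cite{GNRS} proved a Lieb--Robinson bound for fermions whose interaction is smeared over a fixed length. Their result was extended by Hinrichs, Lemm and Siebert~\cite{HLS}, and another regularised setting was treated by Bachmann and De Nittis~\cite{BD}. These arguments need the interaction to be locally bounded, and they do not survive the removal of the ultraviolet cutoff; see also~\cite{Sie} on the discontinuity of the dynamics without cutoff. Very recently, Lemm, Lu and Singh~\cite{LLS} obtained a Lieb--Robinson bound for continuum fermions in dimension one. We know of no linear light cone in the literature for \eqref{e:H} at positive density when $d\ge2$, nor for bosons in any dimension. Here we obtain one at zero temperature, for every $d$ and for both statistics.

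There are two obstacles. The local energy is unbounded, and a large system always contains places where it is large. Furthermore, any truncation of the local energy produces an error that accumulates over long times.

\smallskip

The first obstacle is the one met by Hairer and Labb\'e~\cite{HL18} when solving the multiplicative stochastic heat equation on the whole space. Their solution, which goes back to~\cite{HPP,HL15}, rests on two observations. Since the noise has moments of all orders, it is controlled by $(1+|x|)^a$ for any $a>0$. This loss is then recovered by the weight $e^{(t+\ell)(1+|x|)}$, whose time integral gains a factor $(1+|x|)^{-1}$. For negative $\ell$, one even gets spatial decay up to time $-\ell$.

We let the energy density play the role of the noise, and the commutator that of the solution. We show that the energy density has moments of all orders. It can therefore be truncated at a level that grows like a small power of the distance, with a total error that does not depend on the volume. The Lieb--Robinson inequality for the truncated system is linear with a growing coefficient, and the time-dependent weight closes it. The outcome is a polynomial light cone, with errors smaller than any power. Truncations were used for lattice bosons in~\cite{KVS,DLL}, and lattice interactions that grow in space were studied in~\cite{TWW}.

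\smallskip

To overcome the second obstacle, we put the truncation error back into the Hamiltonian. This error is a local operator $W$ which is small on states of low energy, but large in norm. Let $Z$ be a time average of $W^*W$. Since $Z$ transfers almost no energy, its \emph{powers} are very small on states of low energy. These states therefore lie, to very high accuracy, in the spectral subspace where $Z$ is small. On this subspace $W$ is small in norm, and by the polynomial light cone the subspace can be defined locally. Iterating, we find a lattice Hamiltonian with bounded, rapidly decaying interactions which agrees \emph{exactly} with \eqref{e:H} below a given energy. The use of time averages to control energy transfer is classical~\cite{Buc,HW}, and approximate low-energy truncations of spin systems appear in~\cite{AKL}.

\smallskip

We work under the following hypothesis.

\begin{assumption}\label{ass}
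The potential $V\in C_c^\infty(\R^d)$ is real, even and superstable~\cite{Rue}: there exist $a_0,b_0>0$ such that every finite configuration satisfies
\begin{equation}\label{e:ss}
\sum_{i<j}V(x_i-x_j)\ge\sum_{z\in\Z^d}\big(a_0n_z^2-b_0n_z\big)\;,
\end{equation}
where $n_z$ is the number of points in $z+[0,1)^d$. The length $L$ is an integer, large compared to $1$ and to the range of $V$. The function $U\in C^\infty(\T_L)$ is real, and $U$ and each of its derivatives are bounded uniformly in $L$.
\end{assumption}

For example, \eqref{e:ss} holds if $V\ge0$ and $V(0)>0$. Repeating a configuration periodically shows that \eqref{e:ss} also holds on $\T_L$. Consequently \eqref{e:H} is bounded from below and has compact resolvent. We call $\cE_L$ its lowest eigenvalue, we let $H\ge0$ be the operator \eqref{e:H} minus $\cE_L$, and we set
\[
P_E=\one(H\le E)\;,\qquad \tau_t(A)=e^{itH}Ae^{-itH}\;.
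\]
Let $\cA(x,\rho)$ be the von Neumann algebra generated by the fields with test functions supported within distance $\rho$ of $x$. For fermions, every observable is assumed to be even or odd, and $[A,B]$ denotes the anticommutator when both are odd.

A local operator can create arbitrarily fast particles, so a maximal velocity has to depend on the energy that is supplied. We fix an even function $\vartheta\in C_c^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$, write $\vartheta(\omega)=\int f(s)e^{i\omega s}ds$, and set
\begin{equation}\label{e:filter}
A^E=\int_\R Ef(Es)\,\tau_s(A)\,ds\;.
\end{equation}
The matrix element of $A^E$ between eigenvectors of energies $E_1,E_2$ is that of $A$ multiplied by $\vartheta((E_1-E_2)/E)$. Our main result reads as follows.

\begin{theorem}\label{th:main}
Let $d\ge1$ and let Assumption~\ref{ass} hold, for bosons or fermions. There exist $\kappa=\kappa(d)$ and constants $C$, $(C_m)_{m\ge1}$, independent of $L$, with the following property. Let $E,\rho\ge1$, $A\in\cA(x,\rho)$ and $B\in\cA(x',\rho)$. Then, for every $m\ge1$,
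\[
\big\|[\tau_t(A^E),B^E]\,P_E\big\|\le C_m\,\|A\|\,\|B\|\,|x-x'|^{-m}
\]
whenever $|x-x'|\ge CE^\kappa\,|t|+C(E+\rho)^\kappa$.
\end{theorem}

Without the filter \eqref{e:filter} the cone is still linear, and its slope depends on the required accuracy.

\begin{corollary}\label{cor}
Fix $\rho\ge1$ and $A,B\in\cA(0,\rho)$ independently of $L$, and let $B_x$ be the translate of $B$ by $x\in(\Z/L\Z)^d$. For all $E\ge1$ and $\eps>0$ there exists $v<\infty$ such that
\[
\big\|[\tau_t(A),B_x]\,P_E\big\|\le\eps
\]
for all $L$, all $t\in\R$ and all $x$ with $|x|\ge v(1+|t|)$.
\end{corollary}

\begin{remark}
The energy $E$ is measured from the ground state. If $U=-\mu$ with $\mu>0$, then placing particles in large separated boxes gives $\cE_L\le-cL^d$. By \eqref{e:ss}, the states in the range of $P_E$ then have positive density when $L$ is large. We assume nothing about the spectral gap, the uniqueness of the ground state, or the decay of its correlations.
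\end{remark}

\begin{remark}
If $U$ is a large constant, the ground state is the Fock vacuum and the one-particle sector evolves freely. The velocity therefore grows at least like $\sqrt E$ in general. Our exponent $\kappa$ is much larger than $\frac12$, and we have not tried to optimise it.
\end{remark}

\begin{remark}
We do not treat singular potentials. The theorem also gives no volume-independent velocity for states whose excitation energy is extensive, such as thermal states. In particular, we do not claim that it contains the one-dimensional result of~\cite{LLS}.
\end{remark}

The article is organised in the following way. Section~\ref{sec:lattice} writes the gas as a lattice system with unbounded interactions, and bounds the moments of the local energy. Section~\ref{sec:weights} contains the weighted estimate and the polynomial light cone. In Section~\ref{sec:rep} we construct the exact lattice model, see Theorem~\ref{th:lattice}. In Section~\ref{sec:final} we show that this model has a linear light cone and we prove Theorem~\ref{th:main}.

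\subsection{Notations}

Distances on $\T_L$ are measured with the supremum norm. We set $\Lambda=(\Z/L\Z)^d$ and $\Lambda(z,r)=\{y\in\Lambda:|y-z|\le r\}$.

The constants hidden in $\lesssim$ may depend on $d$, on $V$, on the bounds on $U$, on auxiliary functions fixed once and for all, and on integer exponents such as $m$. They never depend on $L$, on positions, times, energies or scales, nor on the operators considered. A parameter is \emph{large} if it exceeds such a constant. A quantity is $\Oi r$ if it is $\lesssim r^{-m}$ for every $m$. This property is unaffected if we multiply the quantity by a fixed power of $r$, raise it to a fixed positive power, or replace $r$ by a fixed positive power of $r$. When a hypothesis involves $\Oi r$, the constants in the conclusion may depend on those in the hypothesis. The exponents $\kappa_1,\kappa_2,\kappa_3$ depend only on $d$.

\section{Lattice structure and local energy}\label{sec:lattice}

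We first split the one-particle space into cells, in a way that respects smoothness. We then bound the energy of a cell in terms of $H$.

\subsection{Cells and local operators}

Fix a smooth function $\beta:\R\to[0,1]$ supported in $(-\frac12,\frac32)$, such that $\beta(1-s)=\beta(s)$ for all $s$ and $\beta(s)^2+\beta(-s)^2=1$ for $|s|\le\frac12$. By a theorem of Coifman and Meyer~\cite{CM}, the functions
\[
e_{z,n}(x)=\prod_{i=1}^d\sqrt2\,\beta(x_i-z_i)\cos\big(\pi(n_i+\tfrac12)(x_i-z_i)\big)\;,\qquad z\in\Z^d,\ n\in\N^d\;,
\]
form an orthonormal basis of $L^2(\R^d)$. Their supports are short, so their periodisations, indexed by $z\in\Lambda$, form an orthonormal basis of $L^2(\T_L)$.

For $Y\subset\Lambda$, let $\fh_Y$ be the closed span of the $e_{z,n}$ with $z\in Y$. Let $k_Y$ be the operator that multiplies $e_{z,n}$ by $1+\sum_in_i^2$ if $z\in Y$, and by $0$ otherwise. For every integer $a\ge1$,
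\begin{equation}\label{e:sob}
\|k_{\{z\}}^{a/2}\phi\|\lesssim\|\phi\|_{H^a(z+(-1,2)^d)}\;,\qquad
\|\psi\|_{H^a}\lesssim\|k_{\{z\}}^{a/2}\psi\|\quad(\psi\in\fh_{\{z\}})\;.
\end{equation}
Indeed, the $\langle e_{z,n},\phi\rangle$ are Fourier coefficients, for the period $4$, of $\phi$ times a fixed cutoff function, and $\psi$ is this cutoff function times a Fourier series. We set
\[
K_Y=1+\dG(k_Y)\;,\qquad \cD=\bigcap_{m\ge1}\mathrm{Dom}(K_\Lambda^m)\;.
\]
The operators $K_Y$ commute and have integer spectrum. On the Fock space $\cF(\fh_Y)$, the operator $K_Y$ has compact resolvent and dominates the number of particles.

We write $\fA(Y)$ for the von Neumann algebra generated by the fields with test functions in $\fh_Y$, and $\fA(z,r)=\fA(\Lambda(z,r))$. It consists of all bounded operators on the first factor of $\cF\simeq\cF(\fh_Y)\otimes\cF(\fh_{Y^c})$. If $A\in\fA(Y)$ and $B\in\fA(Y^c)$, then $[A,B]=0$. Moreover $\cA(x,\rho)\subset\fA(z,\rho+2)$ if $z$ is a lattice point closest to $x$. For bosons, all operators count as even.

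The functions $\zeta_z(x)=\prod_i\beta(x_i-z_i)^2$ form a partition of unity, so that $H=\sum_{z\in\Lambda}h_z-\cE_L$ with
\[
h_z=\dG\big(-\nabla\cdot\zeta_z\nabla+\zeta_zU\big)+\sum_{i<j}\frac{\zeta_z(x_i)+\zeta_z(x_j)}2\,V(x_i-x_j)\;.
\]
The one-body and two-body operators in $h_z$ only involve positions in a bounded neighbourhood of $z$. We fix $r_*$ such that $e_{y,n}$ vanishes on this neighbourhood for $y\notin Y_z:=\Lambda(z,r_*)$. Then $h_z$ is even and acts only on the factor $\cF(\fh_{Y_z})$.

\begin{lemma}\label{lem:order}
For $m\ge0$, $Y\supset Y_z$ and $\Phi\in\cD$, we have $\|K_Y^mh_z\Phi\|\lesssim\|K_Y^{m+2}\Phi\|$.
\end{lemma}

\begin{proof}
The non-negative operator $K_Y-K_{Y_z}$ commutes with $h_z$ and $K_{Y_z}$. We may therefore take $Y=Y_z$ and work in the $N$-particle sector of $\cF(\fh_Y)$, where $K_Y\ge N$. By \eqref{e:sob}, the norms $\|k_Y^{a/2}\psi\|$ and $\|\psi\|_{H^a}$ are equivalent on $\fh_Y$. Each summand of $h_z$ commutes with the operators $k_Y$ of the particles on which it does not act. Hence each of the $N$ one-body summands contributes $\lesssim\|K_Y^{m+1}\Phi\|$, and each of the fewer than $N^2$ two-body summands contributes $\lesssim\|K_Y^m\Phi\|$.
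\end{proof}

For $\lambda\ge1$ we define the truncation $h_z^\lambda=\one(K_{Y_z}\le\lambda)\,h_z\,\one(K_{Y_z}\le\lambda)$, which is a self-adjoint element of $\fA(Y_z)$. The lemma gives
\begin{equation}\label{e:trunc}
\|h_z^\lambda\|\lesssim\lambda^2\;,\qquad\|(h_z-h_z^\lambda)\Phi\|\lesssim\lambda^{-m}\|K_{Y_z}^{m+2}\Phi\|\;.
\end{equation}
It will be convenient to measure the support, the norm and the roughness of an operator with a single number.

\begin{definition}
Let $r\ge1$. An operator $W$ has \emph{size $r$ at $z$} if $W\in\fA(z,r)$, $\|W\|\le r$, and $\one(K_\Lambda=n)\,W\,\one(K_\Lambda=n')=0$ whenever $|n-n'|>r$.
\end{definition}

Such an operator also has size $r'$ for every $r'\ge r$. Sizes add under sums, and $W^*W$ has size $r^2$ if $r\ge2$. Expanding $s\mapsto e^{isK_\Lambda}We^{-isK_\Lambda}$ in a Fourier series, we can write $W=\sum_{|j|\le r}W_j$ with $\|W_j\|\le r$ and $K_YW_j=W_j(K_Y+j)$ for all $Y\supset\Lambda(z,r)$. Therefore $W$ preserves $\cD$, and for these $Y$
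\begin{equation}\label{e:orderW}
\|K_Y^mW\Phi\|\lesssim r^{m+2}\|K_Y^m\Phi\|\;.
\end{equation}

\subsection{Moments of the local energy}

The next bound replaces the moment estimates on the noise in~\cite{HL18}.

\begin{proposition}\label{prop:moments}
For all $m\ge1$, $E\ge1$ and $z\in\Lambda$, we have $\|K_{\{z\}}^mP_E\|\lesssim E^m$.
\end{proposition}

\begin{proof}
We fix $m$ and take $z=0$. The function $\varphi(x)=\big(1+\sum_i\frac{L^2}{\pi^2}\sin^2\frac{\pi x_i}L\big)^{1/2}$ satisfies $\varphi(x)\ge\frac2\pi|x|$ on $\T_L$, and its derivatives of positive order are bounded uniformly in $L$. For a small $\eps>0$, depending on $m$ but not on $L$, we set
\[
g=\eps e^{-\eps\varphi}\;,\qquad\gamma=\sqrt g\;,\qquad k=\gamma(1-\Delta)\gamma\;,\qquad K=1+\dG(k)\;.
\]
We compute on vectors with finitely many non-zero components, all of them smooth. The range of $P_E$ is a finite-dimensional space of such vectors.

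\step{Step 1: the form bound $K\lesssim1+H$.}
We use geometric localisation in Fock space~\cite{DG}, which amounts to removing a particle at $x$ with probability $g(x)$. Let $\chi=\sqrt{1-g}$. The isometry $\phi\mapsto(\chi\phi,\gamma\phi)$ lifts to an isometry $\Gamma:\cF\to\cF\otimes\cF$, and
\[
0\le\Gamma^*(H\otimes1)\Gamma=\dG\big(\chi(-\Delta+U)\chi\big)+\sum_{i<j}\chi(x_i)^2\chi(x_j)^2V(x_i-x_j)-\cE_L\;.
\]
We subtract this from $H$ and use $-\Delta=\chi(-\Delta)\chi+\gamma(-\Delta)\gamma-|\nabla\chi|^2-|\nabla\gamma|^2$. With $g_i=g(x_i)$ and $C$ independent of $\eps$, we get
\begin{equation}\label{e:coerc}
H\ge\dG(k)-C\sum_ig_i+\sum_{i<j}(g_i+g_j-g_ig_j)V(x_i-x_j)\;.
\end{equation}
Set $\bar g_i=g(y)$ when $x_i\in y+[0,1)^d$, $y\in\Lambda$. For interacting pairs, $g_i+g_j-g_ig_j=(2+O(\eps))\min(\bar g_i,\bar g_j)$. We apply \eqref{e:ss} to the configuration $\{x_i:\bar g_i>s\}$ and integrate over $s>0$, which yields
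\[
\sum_{i<j}\min(\bar g_i,\bar g_j)V(x_i-x_j)\ge\sum_{y\in\Lambda}g(y)\big(a_0n_y^2-b_0n_y\big)\;.
\]
As $V$ is bounded and has finite range, the terms $O(\eps)$ contribute at most $C\eps\sum_yg(y)n_y^2$ in absolute value. For small $\eps$, the last two terms of \eqref{e:coerc} are thus bounded from below by $\sum_yg(y)(a_0n_y^2-Cn_y)\ge-C'\sum_yg(y)$. This sum is bounded uniformly in $L$.

\step{Step 2: the double commutator.} We claim that
\begin{equation}\label{e:dc}
\big|\langle\Psi,[K^m,[K^m,H]]\Psi\rangle\big|\lesssim\|K^m\Psi\|^2\;.
\end{equation}
First, for integers $|n|\le2m+2$ and small $\eps$, we have the equivalence
\begin{equation}\label{e:equiv}
\|k^{n/2}\phi\|\asymp\|\gamma^n\phi\|_{H^n}\;.
\end{equation}
This is an identity for $n=0,1$. One passes from $n$ to $n+2$ because $\gamma^{n+1}(1-\Delta)\gamma^{-n-1}$ differs from $1-\Delta$ by $O(\eps)$ as a map from $H^{n+2}$ to $H^n$. Negative $n$ follow by duality.

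Let $k_i$ denote $k$ acting on the $i$th particle. Then $D=[K,[K,H]]$ equals $\sum_iD_i+\sum_{i<j}D_{ij}$, where
\[
D_i=[k_i,[k_i,-\Delta_{x_i}+U(x_i)]]\;,\qquad D_{ij}=[k_i+k_j,[k_i+k_j,V(x_i-x_j)]]\;.
\]
The differential operator $D_i$ has order at most $4$, and its coefficients and their derivatives are $O(g_i^2)$. The operator $D_{ij}$ has order at most $2$. Its coefficients and their derivatives are $O(g_ig_j)$, since $g_i\asymp g_j$ on their support. By \eqref{e:equiv}, the operators
\[
B_i=k_i^{-1}D_ik_i^{-1}\;,\qquad B_{ij}=(k_ik_j)^{-1/2}D_{ij}(k_ik_j)^{-1/2}
\]
are bounded for each of the norms $\|k_i^a\cdot\|$ and $\|k_j^a\cdot\|$, $a=0,\ldots,m-1$. They commute with the operators $k_l$ of the other particles. Hence $K^aB_iK^{-a}$ and $K^aB_{ij}K^{-a}$ are bounded, uniformly in the number of particles. Taking adjoints, the same holds for $-a$. Since $\sum_ik_i^2+\sum_{i<j}k_ik_j\le K^2$, we obtain for $|a|\le m-1$
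\[
\big|\langle K^{m-1+a}\Psi,DK^{m-1-a}\Psi\rangle\big|
\lesssim\sum_i\|k_iK^{m-1}\Psi\|^2+\sum_{i<j}\|(k_ik_j)^{\frac12}K^{m-1}\Psi\|^2\le\|K^m\Psi\|^2\;.
\]
The scalar product in \eqref{e:dc} is a sum of $m^2$ terms of this form.

\step{Step 3: conclusion.}
Let $\mathfrak m=\|K^mP_E\|<\infty$, attained at a unit vector $\Psi=P_E\Psi$. Then $\|K^mH\Psi\|\le E\mathfrak m$. By Jensen's inequality and the two previous steps,
\begin{align*}
\mathfrak m^{2+\frac1m}&\le\langle\Psi,K^{2m+1}\Psi\rangle\lesssim\langle K^m\Psi,(1+H)K^m\Psi\rangle\\
&=\mathfrak m^2+\mathrm{Re}\,\langle K^m\Psi,K^mH\Psi\rangle-\tfrac12\langle\Psi,[K^m,[K^m,H]]\Psi\rangle\lesssim E\mathfrak m^2\;.
\end{align*}
Thus $\mathfrak m\lesssim E^m$. By \eqref{e:sob} and \eqref{e:equiv}, we have $k_{\{0\}}^a\lesssim k^a$ as forms for $1\le a\le2m$. Inequalities between non-negative forms are preserved by tensor products, so expanding the powers gives $\dG(k_{\{0\}})^{2m}\lesssim\dG(k)^{2m}$. The proposition follows.
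\end{proof}

Minkowski's inequality and a dyadic decomposition of the spectrum of $H$ give, for non-empty $Y$,
\begin{equation}\label{e:KY}
\|K_Y^mP_E\|\lesssim(|Y|E)^m\;,\qquad\|K_Y^m\Phi\|\lesssim|Y|^m\|(1+H)^{m+1}\Phi\|\;.
\end{equation}
Together with Lemma~\ref{lem:order}, this shows that $\cD=\bigcap_m\mathrm{Dom}(H^m)$, so that $e^{itH}$ preserves $\cD$. We will use the even projections
\[
Q_{z,\rho}=\one\big(K_{\Lambda(z,\rho)}\le\rho^{d+2}\big)\in\fA(z,\rho)\;.
\]
If $G\in\fA(z,\rho)$ and $\|G\|\le\rho^{d+2}$, then $Q_{z,\rho}GQ_{z,\rho}$ has size $\rho^{d+2}$ at $z$.

\begin{lemma}\label{lem:smooth}
We have $\|(1-Q_{z,\rho})P_\rho\|=\Oi\rho$. If $W$ has size $r$ at $z$ and $\rho\ge r^2$, then
\begin{equation}\label{e:smooth}
\|(1-Q_{z,\rho})WP_r\|=\Oi\rho\;,\qquad\|(1+H)^jWP_r\|\lesssim r^{(3d+4)j+2}\quad(j\ge0)\;.
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds follow from Markov's inequality, \eqref{e:KY} and \eqref{e:orderW}. For the last one, we write $(1+H)^jW=\sum_{i\le j}\binom ji\mathrm{ad}_H^i(W)(1+H)^{j-i}$ on $\cD$. The operator $\mathrm{ad}_H^i(W)$ is a sum of $O(r^{di})$ products, each made of $W$ and of $i$ factors $h_y$ with $Y_y\subset Y=\Lambda(z,r+2ir_*)$. By Lemma~\ref{lem:order} and \eqref{e:orderW}, the norm of such a product on the range of $P_r$ is $\lesssim r^{2i+2}\|K_Y^{2i}P_r\|\lesssim r^{2i+2+2i(d+1)}$.
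\end{proof}

\section{Weighted estimates}\label{sec:weights}

We now apply the weights of~\cite{HL18} to interactions whose strength grows with the distance.

\begin{lemma}\label{lem:weight}
Let $S\ge1$ and $z\in\Lambda$. For $y\in\Lambda$, let $g_y\in\fA(y,S)$ be even and self-adjoint, with
\[
\|g_y\|\le\mathrm p(y):=S(1+|y-z|)^{1/2}\;.
\]
Let $M$ be the sum of the $g_y$ over any subset of $\Lambda$, and set $\alpha_t(W)=e^{itM}We^{-itM}$. Then, for $W\in\fA(z,S)$, $|t|\le S$ and $R\ge S^{2d+7}$,
\[
\sum_{|y-z|\ge R}\big\|[\alpha_t(W),g_y]\big\|=\|W\|\,\Oi R\;.
\]
\end{lemma}

\begin{proof}
We take $z=0$, $\|W\|=1$ and $t\ge0$. Fix $y$, and split $M=M'+M''$, where $M''$ collects the terms $g_{y'}$ with $|y'-y|\le2S$. Since $M'$ commutes with $g_y$, the operator $F(t)=[\alpha_t(W),g_y]$ solves
\[
F'(t)=i[M',F(t)]+i\big[[M'',\alpha_t(W)],g_y\big]\;.
\]
The first term generates a group of isometries. For $c_t(y)=\|F(t)\|/\mathrm p(y)$, we obtain the inequality of Lieb and Robinson
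\begin{equation}\label{e:LR}
c_t(y)\le2\cdot\one_{|y|\le2S}+2\sum_{|y'-y|\le2S}\mathrm p(y')\int_0^tc_s(y')\,ds\;.
\end{equation}
The sum has at most $(5S)^d$ terms. We set $\nu=4e(5S)^dS$ and $D=4S^4\nu^2$, and we introduce the time-increasing weight
\[
\mathrm e_t(y)=\exp\big((t-2S)\,q(y)\big)\;,\qquad q(y)=\nu\,(D+|y|)^{1/2}\;.
\]
For $t\in[0,S]$ and $|y'-y|\le2S$, it satisfies
\[
\mathrm e_t(y')\le e\cdot\mathrm e_t(y)\;,\qquad
\mathrm p(y')\int_0^t\mathrm e_s(y')\,ds\le\frac{\mathrm p(y')}{q(y')}\,\mathrm e_t(y')\le\frac S\nu\,\mathrm e_t(y')\;.
\]
The integral operator in \eqref{e:LR} therefore has norm at most $\frac12$ for the norm $\sup_{t\le S,\,y}|c_t(y)|/\mathrm e_t(y)$. Since $q\le\nu\sqrt{2D}$ on $\{|y|\le2S\}$, we deduce that
\[
c_t(y)\le4\exp\big(2S\nu\sqrt{2D}-Sq(y)\big)\;.
\]
For $|y|\ge32D$, this is at most $4e^{-Sq(y)/2}\le4e^{-|y|^{1/2}}$, which proves the claim if $R\ge32D$. As $D\lesssim S^{2d+6}$, the case $R<32D$ only occurs for bounded $S$ and $R$. The terms with $|y|<32D$ then have a bounded sum, and the claim holds as well.
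\end{proof}

This yields the polynomial light cone.

\begin{proposition}\label{prop:crude}
There exists $\kappa_1\ge1$ such that, for large $r$ and every $z\in\Lambda$, one can find an even self-adjoint $M\in\fA(z,r^{\kappa_1})$ with $\|M\|\le r^{\kappa_1}$ and
\[
\big\|\big(\tau_t(W)-e^{itM}We^{-itM}\big)P_r\big\|=\Oi r\;,
\]
uniformly over $|t|\le r$ and over all $W$ of size $r$ at $z$.
\end{proposition}

\begin{proof}
We truncate at a level that grows away from $z$:
\[
\lambda=r^{3d+5}\;,\qquad\lambda_y=\lambda(1+|y-z|)^{1/4}\;,\qquad g_y=h_y^{\lambda_y}\;,\qquad\tilde H=\sum_{y\in\Lambda}g_y-\cE_L\;.
\]
For $m>4d$ we have $\sum_y\lambda_y^{-m}\lesssim\lambda^{-m}$, uniformly in $L$. By \eqref{e:trunc} and \eqref{e:KY}, this gives $\|(H-\tilde H)\Phi\|\lesssim\lambda^{-m}\|(1+H)^{m+3}\Phi\|$ on $\cD$. Duhamel's formula then yields
\[
\|(e^{itH}-e^{it\tilde H})\Phi\|\le\Big|\int_0^t\|(H-\tilde H)e^{isH}\Phi\|\,ds\Big|\lesssim|t|\,\lambda^{-m}\|(1+H)^{m+3}\Phi\|\;.
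\]
We use this for both terms of
\[
\tau_t(W)-e^{it\tilde H}We^{-it\tilde H}=(e^{itH}-e^{it\tilde H})We^{-itH}+e^{it\tilde H}W(e^{-itH}-e^{-it\tilde H})\;.
\]
By \eqref{e:smooth}, the norm of this operator on the range of $P_r$ is $\lesssim\lambda^{-m}r^{(3d+4)(m+3)+3}=r^{9d+15-m}$. It is thus $\Oi r$.

For large $r$, the $g_y$ satisfy the hypothesis of Lemma~\ref{lem:weight} with $S=r\lambda^2$. We take $R=S^{2d+7}$ and $M=\sum_{|y-z|<R}g_y$. The norm of $M$ and the radius of its support are bounded by a fixed power of $r$. Finally, Duhamel's formula and Lemma~\ref{lem:weight} give
\[
\|e^{it\tilde H}We^{-it\tilde H}-\alpha_t(W)\|\le\Big|\int_0^t\sum_{|y-z|\ge R}\|[g_y,\alpha_s(W)]\|\,ds\Big|=\Oi r\;.\qedhere
\]
\end{proof}

\section{Bounded representatives}\label{sec:rep}

The purpose of this section is to pass from approximations that are accurate on the range of $P_E$ to expansions that converge in operator norm. We first describe one step of the procedure, and then iterate it.

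\subsection{One step}

\begin{lemma}\label{lem:step}
Set $\kappa_2=2\kappa_1(d+2)$, and fix an integer $n\ge1$. Let $r$ be large, let $E\le r$, let $W$ have size $r$ at $z$, and set $\delta=\|WP_E\|$. Then there exists $G$ of size $r^{\kappa_2}$ at $z$ such that
\[
\|G\|\lesssim r^{\kappa_2}\delta^{1/2}+\Oi r\;,\qquad\|(W-G)P_{E-1/r}\|\le r\,\delta^n+\Oi r\;.
\]
The operator $G$ has the parity of $W$, and it is self-adjoint if $W$ is.
\end{lemma}

The point is that $\kappa_2$ does not depend on $n$.

\begin{proof}
If $\delta>1$ we take $G=W$, so we assume that $\delta\le1$. Fix a Schwartz function $u_0$ with $\|u_0\|_{L^2}=1$ and $u_0(0)\ne0$, whose Fourier transform is supported in $[-\frac12,\frac12]$. Let $\omega=1/(nr)$ and $u(t)=\sqrt\omega\,u_0(\omega t)$. Let $M$ be given by Proposition~\ref{prop:crude} with $r^2$ in place of $r$, and let $\alpha_t$ be the conjugation by $e^{itM}$. We set $\rho=r^{2\kappa_1}$ and
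\[
Z=\int_\R|u(t)|^2\,\tau_t(W^*W)\,dt\;,\qquad\bar Z=\int_\R|u(t)|^2\,\alpha_t(W^*W)\,dt\in\fA(z,\rho)\;.
\]
The times $|t|>r^2$ contribute $\Oi r$ to both integrals. By Proposition~\ref{prop:crude}, there is a number $\eta>0$ such that
\[
\|(Z-\bar Z)P_E\|\le\eta=\Oi r\;.
\]
We define $\theta=\delta+\eta^{1/2}$ and the even projection $\Pi=\one(\bar Z\le\theta)\in\fA(z,\rho)$. We abbreviate $P=P_{E-1/r}$.

\step{Step 1: $W$ is small on the range of $\Pi$.}
For $\Phi\in\cF$, the function $F(t)=u(t)\alpha_t(W)\Phi$ has its Fourier transform supported in $[-\Omega,\Omega]$, with $\Omega=2\|M\|+1\le3\rho$. By Fourier inversion, the Cauchy--Schwarz inequality and Plancherel's theorem,
\[
|u(0)|^2\,\|W\Phi\|^2=\|F(0)\|^2\le\frac\Omega\pi\int_\R\|F(t)\|^2dt=\frac\Omega\pi\langle\Phi,\bar Z\Phi\rangle\;.
\]
Since $|u(0)|^2\gtrsim1/r$, we obtain
\begin{equation}\label{e:WPi}
\|W\Pi\|\lesssim(r\rho\,\theta)^{1/2}\;.
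\end{equation}

\step{Step 2: states of low energy are almost in the range of $\Pi$.}
The Fourier transform of $|u|^2$ is supported in $[-\omega,\omega]$. Hence $ZP_{E'}=P_{E'+\omega}ZP_{E'}$ for every $E'$. If $E'+\omega\le E$, the norm of this operator is at most $\|P_EW^*WP_E\|=\delta^2$. It follows that, for $0\le i\le n$,
\[
Z^iP=P_EZ^iP\;,\qquad\|Z^iP\|\le\delta^{2i}\;.
\]
On the range of $1-\Pi$, the operator $\bar Z$ has an inverse of norm at most $1/\theta$. We multiply the identity
\[
\bar Z^n=Z^n+\sum_{i=0}^{n-1}\bar Z^{n-1-i}(\bar Z-Z)Z^i
\]
by $\bar Z^{-n}(1-\Pi)$ on the left and by $P$ on the right. As $\delta^2/\theta\le\delta\le1$, this gives
\begin{equation}\label{e:PiP}
\|(1-\Pi)P\|\le\Big(\frac{\delta^2}\theta\Big)^n+\frac\eta\theta\sum_{i=0}^{n-1}\Big(\frac{\delta^2}\theta\Big)^i\le\delta^n+n\,\eta^{1/2}\;.
\end{equation}

\step{Step 3: definition of $G$.}
If $W$ is self-adjoint, we set
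\[
\bar G=W-(1-\Pi)W(1-\Pi)=\Pi W+(1-\Pi)W\Pi\;.
\]
Otherwise we set $\bar G=W\Pi$. In both cases $\|\bar G\|\le2\|W\Pi\|\le2r$ and $\|(W-\bar G)P\|\le r\|(1-\Pi)P\|$. With $Q=Q_{z,\rho}$, the operator $G=Q\bar GQ$ has size $\rho^{d+2}=r^{\kappa_2}$ at $z$, and \eqref{e:WPi} gives the bound on its norm. Moreover
\begin{equation}\label{e:sandwich}
W-Q\bar GQ=(1-Q)W+Q(W-\bar G)+Q\bar G(1-Q)\;.
\end{equation}
On the range of $P$, the first and third terms are $\Oi r$ by Lemma~\ref{lem:smooth}, and the second is controlled by \eqref{e:PiP}.
\end{proof}

\subsection{Iteration}

The following elementary fact will be used twice.

\begin{lemma}\label{lem:rec}
Fix $1<p<J$ and $c\ge0$, and let $r_{k+1}=r_k^{p}$. Suppose that the numbers $\delta_k\ge0$ satisfy
\[
\delta_0=O(r_0^{-\infty})\;,\qquad\delta_{k+1}\le r_k^c\,\delta_k^J+O(r_k^{-\infty})\;.
\]
If $r_0$ is large, then $\delta_k=O(r_k^{-\infty})$, uniformly in $k$ and $r_0$.
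\end{lemma}

\begin{proof}
Write $\delta_k=r_k^{-a_k}$. There is a non-decreasing function $\mu$ tending to infinity, which depends only on $p$ and on the implicit constants, such that $a_0\ge\mu(r_0)$ and
\[
a_{k+1}\ge\min\big\{(Ja_k-c-1)/p,\ \mu(r_k)\big\}\;.
\]
Fix $\theta\in(1,J/p)$. If $\mu(r_0)$ is large, an induction gives $a_k\ge\mu(r_0)\ge1$ and $a_{k+1}\ge\min\{\theta a_k,\mu(r_k)\}$. Hence $a_k\ge\min_{0\le i\le k}\theta^{k-i-1}\mu(r_i)$. Given $m$, the terms for which $k-i$ exceeds some $i_m$ are at least $m$. For the other terms $r_i\ge r_k^{1/p^{i_m}}$, so they are at least $m$ once $r_k$ exceeds a constant depending on $m$. For smaller $r_k$ we use $\delta_k\le1$.
\end{proof}

We set $\kappa_3=\kappa_2+1$. Given $r_0\ge2$, the scales $r_k$ are from now on defined by $r_{k+1}=r_k^{\kappa_3}$.

\begin{definition}
An operator $G$ is \emph{quasi-local at $z$ on scale $r_0$} if $G=\sum_{k\ge0}G_k$, where the $G_k\in\fA(z,r_k)$ have a common parity, $\|G_0\|\le r_0$, and $\|G_k\|=O(r_k^{-\infty})$ for $k\ge1$.
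\end{definition}

\begin{proposition}\label{prop:rep}
Let $r_0\ge E+1$ be large and let $X$ be an operator defined on $\cD$. Suppose that for every $r\ge r_0$ there is an operator $X_r$ of size $r$ at $z$, with a parity independent of $r$, such that $\|(X-X_r)P_{E+1}\|=\Oi r$. Then there exists $G$ of the same parity, quasi-local at $z$ on scale $r_0$, such that
\[
XP_E=GP_E\;.
\]
If all $X_r$ are self-adjoint, then so are all $G_k$.
\end{proposition}

\begin{proof}
Set $E_0=E+1$ and $E_{k+1}=E_k-1/(2r_k)$, so that $E_k\ge E$ for all $k$. We construct $G_k$ such that both $G_k$ and $\Sigma_k=G_0+\cdots+G_k$ have size $r_k$ at $z$, and we set $\delta_k=\|(X-\Sigma_k)P_{E_k}\|$.

We start with $G_0=X_{r_0}$, so that $\delta_0=O(r_0^{-\infty})$. Given $\Sigma_k$, the operator $W=X_{r_k}-\Sigma_k$ has size $2r_k$, and $\|WP_{E_k}\|\le\delta_k+O(r_k^{-\infty})$. We let $G_{k+1}$ be the operator given by Lemma~\ref{lem:step} for $W$, with a fixed integer $n>\kappa_3$. Then $\Sigma_{k+1}$ has size $r_k+(2r_k)^{\kappa_2}\le r_{k+1}$. Since $X-\Sigma_{k+1}=(X-X_{r_k})+(W-G_{k+1})$, we have
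\[
\delta_{k+1}\le r_k^2\,\delta_k^n+O(r_k^{-\infty})\;,\qquad\|G_{k+1}\|\lesssim r_k^{\kappa_2}\delta_k^{1/2}+O(r_k^{-\infty})\;.
\]
Lemma~\ref{lem:rec} gives $\delta_k=O(r_k^{-\infty})$, and therefore $\|G_{k+1}\|=O(r_{k+1}^{-\infty})$. The series converges in norm, and $XP_E=GP_E$ because $\delta_k\to0$.
\end{proof}

\subsection{The Hamiltonian and the observables}

We can now show that, at low energy, the gas is a lattice system with bounded interactions.

\begin{theorem}\label{th:lattice}
For every $E\ge1$ there exist a large $r_0\lesssim E^4$ and operators $G_z=\sum_kG_{z,k}$, $z\in\Lambda$, with the following properties. Each $G_z$ is quasi-local at $z$ on scale $r_0$, all $G_{z,k}$ are even and self-adjoint, and
\[
HP_E=H_{\rm eff}P_E\;,\qquad\text{where}\quad H_{\rm eff}=\sum_{z\in\Lambda}G_z-\cE_L\;.
\]
In particular, $e^{itH}P_E=e^{itH_{\rm eff}}P_E$ for all $t\in\R$.
\end{theorem}

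\begin{proof}
We apply Proposition~\ref{prop:rep} to $X=h_z$ and $X_r=h_z^\lambda$ with $\lambda=r^{1/3}$. For large $r$, this operator has size $r$ at $z$. By \eqref{e:trunc} and \eqref{e:KY}, we have $\|(X-X_r)P_{E+1}\|\lesssim r^{-m/3}(E+1)^{m+2}$, which is $\Oi r$ for $r\ge(E+1)^4$. This gives $h_zP_E=G_zP_E$. The last claim holds because $H$ and $H_{\rm eff}$ agree on the range of $P_E$ and leave it invariant.
\end{proof}

\begin{lemma}\label{lem:obs}
Let $E,\rho\ge1$ and $A\in\fA(z,\rho)$ with $\|A\|\le1$. There exists $G_A$, with the parity of $A$ and quasi-local at $z$ on a scale $\lesssim(E+\rho)^{\kappa_1(d+2)^2}$, such that $A^EP_{2E}=G_AP_{2E}$.
\end{lemma}

\begin{proof}
Write $P=P_{2E+1}$, and let $s\ge4E+\rho$ be large. The operator $\bar A=Q_{z,s}AQ_{z,s}$ has size $s'=s^{d+2}$ at $z$. Both $A^E$ and $\bar A^E$ map the range of $P$ into that of $P_{4E}$, so that, by Lemma~\ref{lem:smooth},
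\[
\|(A^E-\bar A^E)P\|\lesssim\|P_{4E}(A-\bar A)P_{4E}\|=\Oi s\;.
\]
Let $M$ be given by Proposition~\ref{prop:crude} with $r=s'$, set $s''=(s')^{\kappa_1}$, and define
\[
\hat A=\int_\R Ef(Et)\,e^{itM}\bar Ae^{-itM}dt\in\fA(z,s'')\;.
\]
Since $f$ is a Schwartz function, $\|\hat A\|\lesssim1$ and $\|(A^E-\hat A)P\|=\Oi s$. With $Q=Q_{z,s''}$, the operator $X_r=Q\hat AQ$ has size $r=(s'')^{d+2}$ at $z$. We decompose $A^E-X_r$ as in \eqref{e:sandwich}. Using $A^EP=P_{4E}A^EP$ and Lemma~\ref{lem:smooth}, we find $\|(A^E-X_r)P\|=\Oi r$. Proposition~\ref{prop:rep} concludes the proof.
\end{proof}

\section{The linear light cone}\label{sec:final}

It remains to show that $\sigma_t(A)=e^{itH_{\rm eff}}Ae^{-itH_{\rm eff}}$ has a linear light cone in operator norm. For spin systems, results of this type are due to Chen and Lucas~\cite{CL} and to Kuwahara and Saito~\cite{KS}. We need infinite-dimensional sites, fermions, and control of the dependence on $r_0$, so we give a proof. It is an induction on scales that tolerates a bounded number of bad steps, in the manner of~\cite{DK}.

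\begin{proposition}\label{prop:linear}
Let $H_{\rm eff}$ and $r_0$ be as in Theorem~\ref{th:lattice}. Set $b=2d+8$, $T_0=\lceil r_0^2\rceil$ and $v=12\,T_0^{b-1}$. If $R\ge v(T_0+|t|)$ and $A\in\fA(z,R/2)$, then there exists $A'\in\fA(z,R)$, of the same parity, with
\[
\|\sigma_t(A)-A'\|=\|A\|\,\Oi R\;.
\]
\end{proposition}

\begin{proof}
For $T\ge T_0$, let $\mathcal C(T,\ell)\le2$ be the supremum of $\|[\sigma_t(A),B]\|$ over $z\in\Lambda$, $|t|\le T$, and over $A\in\fA(z,\sqrt T)$ and $B\in\fA(\Lambda(z,\ell)^c)$ of norm at most $1$. We call a term $G_{y,k}$ \emph{long} if $r_k>\sqrt T$, and \emph{short} otherwise, and we call $\Lambda(y,r_k)$ its support. If the radius of a ball is at most a fixed power of $T$, then the norms of the long terms whose support meets the ball add up to $\Oi T$. All approximations below preserve parity.

\step{Step 1: a polynomial cone.} We claim that
\begin{equation}\label{e:poly}
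\mathcal C(T,T^b)=\Oi T\;.
\end{equation}
Let $g_y$ be the sum of the short terms $G_{y,k}$. These operators satisfy the hypothesis of Lemma~\ref{lem:weight} with $S=T$. Let $M$ be their sum over $|y-z|<T^{2d+7}$. For $A\in\fA(z,\sqrt T)$, the operator $\alpha_s(A)=e^{isM}Ae^{-isM}$ belongs to $\fA(z,T^b)$. For $|s|\le T$, its commutator with $H_{\rm eff}-M$ has norm $\|A\|\Oi T$. This follows from Lemma~\ref{lem:weight} for the short terms, and from the observation above for the long ones. Duhamel's formula gives $\|\sigma_t(A)-\alpha_t(A)\|=\|A\|\Oi T$, whence \eqref{e:poly}.

\step{Step 2: large supports.}
Let $\rho,\ell\le T^{2b+1}$, $A\in\fA(z,\rho)$ and $|t|\le T$. We claim that there exists $A'\in\fA(z,\rho+\ell+\sqrt T)$ with $\|A'\|=\|A\|$ and
\begin{equation}\label{e:cut}
\|\sigma_t(A)-A'\|\le\big(T^c\,\mathcal C(T,\ell)+\Oi T\big)\|A\|\;,\qquad c=(2b+1)d+2\;.
\end{equation}
Let $Y=\Lambda(z,\rho+\ell+\sqrt T)$, and let $H_\partial$ be the sum of the terms whose support meets both $Y$ and $Y^c$. We let $A'\in\fA(Y)$ be the evolution of $A$ under $H_{\rm eff}-H_\partial$ at time $t$. Then
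\[
\|\sigma_t(A)-A'\|\le T\sup_{|s|\le T}\|[H_\partial,\sigma_s(A)]\|\;.
\]
The long terms of $H_\partial$ contribute $\|A\|\Oi T$. For a short term of $H_\partial$ we have $|y-z|>\rho+\ell$, so that
\[
\|[G_{y,k},\sigma_s(A)]\|=\|[\sigma_{-s}(G_{y,k}),A]\|\le\mathcal C(T,\ell)\,\|G_{y,k}\|\,\|A\|\;.
\]
The norms of these terms add up to $O(r_0T^{(2b+1)d})$, and \eqref{e:cut} follows.

\step{Step 3: induction on scales.}
Let $J=b+2$ and $\ell_0=T_0^b$, and define
\[
T_{j+1}=T_j^{b+1}\;,\qquad\ell_{j+1}=\sqrt{T_{j+1}}+T_j^b\big(\ell_j+\sqrt{T_j}\big)+JT_j^b\;.
\]
Then $\ell_{j+1}/T_{j+1}\le\ell_j/T_j+(J+2)T_j^{-1/2}$. Since $T_0$ is large,
\begin{equation}\label{e:speed}
\ell_j\le2\,T_0^{b-1}\,T_j\qquad\text{for all }j\ge0\;.
\end{equation}
In particular $\ell_{j+1}\le T_j^{2b+1}$. We show that $\delta_j=\mathcal C(T_j,\ell_j)$ is $O(T_j^{-\infty})$. For $j=0$ this is \eqref{e:poly}.

Write $T=T_j$, and let $|s|\le T$ and $A\in\fA(z,\rho)$ with $\rho\le\ell_{j+1}$. We apply \eqref{e:cut} with $\ell=\ell_j$ and with $\ell=T^b$, and we call the two approximations $A_1$ and $A_1+A_2$. This gives $\sigma_s(A)=A_1+A_2+A_3$, where
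\begin{align*}
A_1&\in\fA(z,\rho+\ell_j+\sqrt T)\;,&\|A_1\|&=\|A\|\;,\\
A_2&\in\fA(z,\rho+\ell_j+\sqrt T+T^b)\;,&\|A_2\|&\le\eta\,\|A\|\;,
\end{align*}
with $\eta=T^c\delta_j+\Oi T$, and where $\|A_3\|\le\eta'\|A\|$ with $\eta'=\Oi T$.

Now let $A\in\fA(z,\sqrt{T_{j+1}})$ have norm at most $1$, and let $|t|\le T_{j+1}$. We use this decomposition $N=T^b$ times in succession, with $s=t/N$. We stop decomposing a term as soon as it has been of type $A_3$ once, or of type $A_2$ a total of $J$ times. The terms that are never stopped belong to $\fA(z,\ell_{j+1})$. Since $\sigma_s$ is an isometry, the stopped terms have total norm at most
\[
(N\eta)^J+N\eta'\sum_{i<J}(N\eta)^i\;.
\]
Hence $\delta_{j+1}\le T_j^{c'}\delta_j^J+O(T_j^{-\infty})$ for some $c'=c'(d)$. As $J>b+1$, Lemma~\ref{lem:rec} gives $\delta_j=O(T_j^{-\infty})$.

\step{Step 4: arbitrary times.}
Let $R$, $t$ and $A$ be as in the statement, and choose $j$ with $vT_j\le R<vT_{j+1}$. Then $R\le T_j^{2b+1}$. We divide $[0,t]$ into at most $2R/(vT_j)$ intervals of length at most $T_j$, and apply \eqref{e:cut} with $\ell=\ell_j$ on each of them. By \eqref{e:speed}, each interval increases the radius of the support by at most $3T_0^{b-1}T_j$, so the total increase is at most $R/2$. By Step~3, the total error is $\|A\|\,O(T_j^{-\infty})=\|A\|\,\Oi R$.
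\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume that $\|A\|=\|B\|=1$. Set $R=|x-x'|$ and let $z,z'$ be lattice points closest to $x,x'$. Let $H_{\rm eff}$ be given by Theorem~\ref{th:lattice} at energy $3E$. Let $G_A$ and $G_B$ be given by Lemma~\ref{lem:obs}, with $\rho+2$ in place of $\rho$. Each of $A^E$ and $B^E$ raises the energy by at most $E$. Therefore $\tau_t(A^E)P_{2E}=\sigma_t(G_A)P_{2E}$, and we have the exact identity
\[
[\tau_t(A^E),B^E]\,P_E=[\sigma_t(G_A),G_B]\,P_E\;,\qquad t\in\R\;.
\]
The numbers $v$ and $T_0$ of Proposition~\ref{prop:linear} are bounded by a constant times a power of $E$. The scales of $G_A$ and $G_B$ are bounded by a constant times a power of $E+\rho$. For suitable $\kappa$ and $C$, the hypothesis of the theorem thus implies that $R/4\ge v(T_0+|t|)$ and that these two scales are at most $R/8$.

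Up to errors $\Oi R$ in norm, we can then replace $G_A$ and $G_B$ by elements of $\fA(z,R/8)$ and $\fA(z',R/8)$ of norm $\lesssim R$. By Proposition~\ref{prop:linear}, $\sigma_t(G_A)$ is at distance $\Oi R$ from an element of $\fA(z,R/4)$ with the parity of $A$. The balls $\Lambda(z,R/4)$ and $\Lambda(z',R/8)$ are disjoint, so $\|[\sigma_t(G_A),G_B]\|=\Oi R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We may assume that $\|A\|,\|B\|\le1$. We may also assume that $L$ is large compared to $\rho$, since $|x|\ge v$. Let $X$ stand for $A$ or $B_x$. We claim that, for every $F\ge1$,
\begin{equation}\label{e:tail}
\lim_{F'\to\infty}\|(1-P_{F'})XP_F\|=0\;,
\end{equation}
uniformly in $L$ and $x$. Indeed, $X\in\fA(Y)$ for a lattice ball $Y$ of radius $\rho+2$, and up to translation the pair $(X,K_Y)$ does not depend on $L$ or $x$. Let $Q^\lambda=\one(K_Y\le\lambda)$. By \eqref{e:KY}, $\|X(1-Q^\lambda)P_F\|$ is uniformly small for large $\lambda$. Since $Q^\lambda$ has finite rank on $\cF(\fh_Y)$, the operator $W=Q^{\lambda'}XQ^\lambda$ converges in norm to $XQ^\lambda$ as $\lambda'\to\infty$. The size of $W$ does not depend on $L$ or $x$, so $\|(1+H)WP_F\|$ is uniformly bounded by \eqref{e:smooth}. This proves \eqref{e:tail}.

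Let $\delta>0$. We choose $F\ge E$ such that $\|(1-P_F)XP_E\|\le\delta$, and then $F'\ge2F$ such that $\|(1-P_{F'/2})XP_F\|\le\delta$, for both choices of $X$. Since $\vartheta=1$ on $[-\frac12,\frac12]$, we have $P_{F'/2}(X-X^{F'})P_F=0$, and hence $\|(X-X^{F'})P_F\|\lesssim\delta$. We write
\[
\tau_t(A)B_x-\tau_t(A^{F'})B_x^{F'}=\tau_t(A-A^{F'})\big(P_F+(1-P_F)\big)B_x+\tau_t(A^{F'})(B_x-B_x^{F'})\;,
\]
and similarly for the product in the opposite order. This shows that
\[
\big\|\big([\tau_t(A),B_x]-[\tau_t(A^{F'}),B_x^{F'}]\big)P_E\big\|\lesssim\delta\;,
\]
uniformly in $t$. We fix $\delta$ so that the left hand side is at most $\eps/2$. Theorem~\ref{th:main} at energy $F'$ bounds the norm of $[\tau_t(A^{F'}),B_x^{F'}]P_E$ by $\eps/2$ when $|x|\ge v(1+|t|)$ and $v$ is large enough.
\end{proof}

\end{document}
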